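\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{The Littlewood--Paley Inequality for Permuted Lacunary Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Hare and Klemes that a partition of the integers
into intervals has the Littlewood--Paley property,
\[ \|Sf\|_{L^p}\simeq\|f\|_{L^p},\qquad 1<p<\infty, \]
as soon as the lengths of the intervals, listed in some order, form a lacunary
sequence. We obtain the same growth in $p$ as for the dyadic partition, as well
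as estimates with scalar and matrix $A_2$ weights. The proof combines a sparse
domination of the integrated square function with the observation that the
endpoints form a Sidon set at every scale.
\end{abstract}

\section{Introduction}

A partition of $\Z$ into intervals $R_j$ splits a function on the circle into
the pieces $f_j$ given by $\widehat{f_j}=1_{R_j}\widehat f$. One says that the
partition has the Littlewood--Paley property if
\begin{equation}\label{LP}
  C_p^{-1}\|f\|_{L^p(\T)}\le\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^p(\T)}
  \le C_p\|f\|_{L^p(\T)}
\end{equation}
for all $1<p<\infty$. The classical example is the partition into dyadic
blocks. Sj\"ogren--Sj\"olin \cite{SS} showed that the property survives
finitely many lacunary refinements. By a theorem of Rubio de Francia
\cite{RdF}, the upper estimate holds for every partition when $p\ge2$. For
$p<2$ it fails already for intervals of equal length.

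In the dyadic case much finer information is available. The constant in the
upper estimate grows like $(p-1)^{-3/2}$ as $p\to1$, by Bourgain \cite{B}. The
endpoint behaviour was found by Tao--Wright \cite{TW}, and the sharp weighted
bound $[w]_{A_2}^{3/2}$ by Lerner \cite{Ler}. For arbitrary partitions, in
contrast, even $A_1$ weights are now known not to suffice on $L^2$
\cite{ShSh,Kr}.

\medskip

It is natural to ask whether it is only the lengths of the dyadic blocks that
matter, or also their order. A rearrangement can change the geometry
completely: on the line, intervals of lengths $2^{-j}$ can be laid out as the
gaps of a Cantor set. Hare and Klemes \cite{HK1} found a partition that has the
Littlewood--Paley property but does not arise from finitely many lacunary
refinements. In \cite{HK2} they proved \eqref{LP} for all arrangements of
intervals whose lengths $\ell_j$ satisfy $\ell_{j+1}/\ell_j\to\infty$; see also
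\cite{Leb}. They conjectured that it is enough to have
\[ \ell_{j+1}/\ell_j\ge\lambda>1 . \]
To our knowledge this has remained open, even for $\ell_j=2^j$. An important
advance on general partitions is due to
Bakas--Ciccone--Di~Plinio--Fraccaroli--Parissis--Vitturi \cite{BCD}. They
showed that square function and multiplier bounds, including sparse and scalar
weighted ones, are governed by a Zygmund type inequality for the set of
endpoints, imposed at every scale. For a given partition, that inequality still
has to be verified.

In this paper we prove the conjecture, and we determine exactly which sequences
of lengths give \eqref{LP} in every arrangement. On the line, the square
function $S$ of any such partition satisfies
\[ \|S\|_{L^p\to L^p}\lesssim p\,(p')^{3/2},\qquad
   \|S\|_{L^2(w)\to L^2(w)}\lesssim[w]_{A_2}^{3/2}, \]
so that rearranging the dyadic blocks costs no more than a constant. We also
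prove estimates with matrix weights.

The analytic part follows the scheme that Hyt\"onen, Petermichl and Volberg
\cite{HPV} devised for the matrix weighted dyadic square function. One works
with the integrated form of the square function, freezes the weight on a
stopping interval, and stops again when either the weight or the frozen
function has grown. In \cite{HPV} the second rule relies on the known
unweighted weak type of the square function. Here the unweighted bound is the
very thing to be proved. We replace it by a direct $L^2$ estimate between two
generations of stopping intervals, which needs only one arithmetic fact: at
every scale the endpoints form a Sidon set, up to splitting them in two. We
deduce this fact from Pisier's entropy criterion \cite{P1,P2}. Once it is
known, the scalar estimates can also be approached through \cite{BCD}, and
general passages from scalar sparse bounds to matrix weights can be found in
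\cite{NPTV,LL}. We give a direct proof.

\section{Notation}

We write $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int f(x)e(-x\xi)\dd x$. The
Fourier multiplier with symbol $m$ is $m(D)$, and $P_\omega=1_\omega(D)$.

A \emph{partition} of $\R$ is a collection $\Omega$ of at least two disjoint
open intervals whose union has full measure. Half-lines are allowed. We put
\[ E=\R\setminus\bigcup_{\omega\in\Omega}\omega,\qquad
   \delta(\xi)=\dist(\xi,E). \]
Our standing assumption is that, for some $K\ge1$,
\begin{equation}\label{K}
  \sum_{\omega\in\Omega:\ |\omega|\le t}|\omega|\le Kt\qquad\text{for all }t>0 .
\end{equation}
If at most $N$ of the lengths lie in each range $[t,2t)$, then \eqref{K} holds
with $K=4N$. Conversely, \eqref{K} allows at most $2K$ lengths in such a range.
A lacunary sequence of ratio $\lambda$ has $K=\lambda/(\lambda-1)$. An interval
with endpoints in $E$ is, up to a null set, a union of members of $\Omega$.
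Therefore any non-overlapping intervals $[a_i,b_i]$ with endpoints in $E$
satisfy
\begin{equation}\label{her}
  \sum_{i:\ b_i-a_i\le t}(b_i-a_i)\le Kt .
\end{equation}

Functions $f$ take values in $\C^d$, and functions
$h=(h_\omega)_{\omega\in\Omega}$ in $\ell^2(\Omega;\C^d)$. In both spaces the
norm is $|\cdot|$ and the inner product is $(\cdot,\cdot)$. Matrices act on
each component of $h$. Implicit constants depend only on $K$ and $d$.

The average over an interval $I$ is $\av{\cdot}_I$, and
$\av{g}_{r,I}=\av{|g|^r}_I^{1/r}$. With $M$ the uncentred maximal operator, let
$M_rg=(M|g|^r)^{1/r}$. We use the average with tails
\[ \av{g}^*_{r,J}=\sum_{k\ge1}9^{-k}\av{g}_{r,3^kJ}\le\inf_JM_rg , \]
where $3^kJ$ is the concentric dilate. The half-open dyadic intervals of $\R$
form the collection $\mathcal D$.

A matrix weight $W$ is a locally integrable function whose values are positive
definite $d\times d$ matrices almost everywhere. Its characteristics are
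\[ [W]_{A_2}=\sup_I\big\|\av{W}_I^{1/2}\av{W^{-1}}_I^{1/2}\big\|^2,\qquad
   [W]_{A_\infty}=\sup_{v\ne0}\,[(Wv,v)]_{A_\infty}, \]
where $[w]_{A_\infty}=\sup_I\av{M(w1_I)}_I/\av{w}_I$ and $I$ runs over all
intervals. One has $[W]_{A_\infty}+[W^{-1}]_{A_\infty}\lesssim[W]_{A_2}$
\cite[Section 4]{NPTV}. We need the reverse H\"older inequality of \cite{HP}:
there is an absolute $c_0\in(0,\frac18]$ such that
\begin{equation}\label{RH}
  \av{w}_{1/(1-4\eta),I}\le2\av{w}_I\qquad
  \text{whenever }0<\eta\le c_0/[w]_{A_\infty}.
\end{equation}

Fix a smooth nondecreasing $\vartheta$ that vanishes on $(-\infty,1]$ and
equals $1$ on $[2,\infty)$. For $\omega=(a,b)$ and $j\in\Z$ let
\[ \theta_{\omega,j}(\xi)=\vartheta(2^{-j}(\xi-a))\,\vartheta(2^{-j}(b-\xi)),
   \qquad \psi_{\omega,j}=\theta_{\omega,j}-\theta_{\omega,j+1},\qquad
   \widetilde\psi_{\omega,j}=\theta_{\omega,j-1}-\theta_{\omega,j+2}, \]
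omitting the factor of an infinite endpoint. Then $\psi_{\omega,j}\ge0$,
$\sum_j\psi_{\omega,j}=1_\omega$ and
$\psi_{\omega,j}\widetilde\psi_{\omega,j}=\psi_{\omega,j}$. Both
$\psi_{\omega,j}$ and $\widetilde\psi_{\omega,j}$ are supported in
\begin{equation}\label{supp}
  \{\xi\in\omega:\ 2^{j-1}\le\delta(\xi)\le2^{j+3}\},
\end{equation}
a set of measure at most $2^{j+4}$, and their $k$th derivatives are
$O_k(2^{-jk})$. For $I\in\mathcal D$ with $|I|=2^{-j}$ we set
\[ \Delta_If=\big(\psi_{\omega,j}(D)f\big)_{\omega\in\Omega},\qquad
   \widetilde\Delta_Ih=\big(\widetilde\psi_{\omega,j}(D)h_\omega\big)_{\omega\in\Omega}. \]
The square function of $\Omega$ and its smooth version are
\[ S_Wf=\Big(\sum_\omega|W^{1/2}P_\omega f|^2\Big)^{1/2},\qquad
   G_Wf=\Big(\sum_{\omega,j}|W^{1/2}\psi_{\omega,j}(D)f|^2\Big)^{1/2}. \]
We write $S$ when $d=1$ and $W=1$. Their integrated forms are
\begin{equation}\label{int}
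  \|G_Wf\|_2^2=\sum_{I\in\mathcal D}\int_I|W^{1/2}\Delta_If|^2,\qquad
  \Lambda(f,h):=\sum_\omega\int(P_\omega f,h_\omega)
  =\sum_{I\in\mathcal D}\int_I(\Delta_If,\widetilde\Delta_Ih).
\end{equation}
The second identity is Plancherel's theorem, with the sum taken scale by scale.

\section{Results}

Our main result contains the conjecture of Hare and Klemes.

\begin{theorem}\label{thm:HK}
For a sequence $(\ell_j)_{j\ge1}$ of positive integers the following are
equivalent.
\begin{enumerate}
\item[(i)] $\sup_{t>0}\#\{j:\ t\le\ell_j<2t\}<\infty$.
\item[(ii)] Every partition of $\Z$ into intervals $R_j$ with $\#R_j=\ell_j$
satisfies \eqref{LP} for all $1<p<\infty$.
\item[(iii)] There is $p\in(1,\infty)$, $p\ne2$, for which every such partition
satisfies \eqref{LP}.
\end{enumerate}
\end{theorem}

It will follow from quantitative estimates on the line.

\begin{theorem}\label{thm:line}
Let $\Omega$ be a partition of $\R$ that satisfies \eqref{K}. Then
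\begin{enumerate}
\item[(a)] $\|Sf\|_p\lesssim p\,(p')^{3/2}\|f\|_p$ for $1<p<\infty$;
\item[(b)] $\|Sf\|_{L^2(w)}\lesssim[w]_{A_2}^{3/2}\|f\|_{L^2(w)}$ for scalar
$A_2$ weights;
\item[(c)] for matrix $A_2$ weights,
\begin{align*}
 \|G_Wf\|_2&\lesssim[W]_{A_2}^{1/2}[W^{-1}]_{A_\infty}\|W^{1/2}f\|_2
   \lesssim[W]_{A_2}^{3/2}\|W^{1/2}f\|_2,\\
 \|S_Wf\|_2&\lesssim[W]_{A_2}^{1/2}[W^{-1}]_{A_\infty}[W]_{A_\infty}^{1/2}
   \|W^{1/2}f\|_2\lesssim[W]_{A_2}^{2}\|W^{1/2}f\|_2 .
\end{align*}
\end{enumerate}
The exponent $3/2$ is optimal in each of its three occurrences.
\end{theorem}

The earlier result \cite{HK2} for arbitrary arrangements required
$\ell_{j+1}/\ell_j\to\infty$ in order to reach all $p$. We do not know whether
the exponent $2$ for $S_W$ is optimal when $d\ge2$, and we have not tracked the
dependence on $K$.

The proof rests on two propositions. The first is the only place where
\eqref{K} enters.

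\begin{proposition}\label{prop:sidon}
Let $\Omega$ be a finite partition that satisfies \eqref{K}, let $j\in\Z$, and
put $Z=\{\lfloor2^{-j}\xi\rfloor:\xi\in E\}$. Then
\[ \Big\|\sum_{k\in Z}c_ke(kx)\Big\|_{L^q(0,1)}
   \lesssim\sqrt q\,\Big(\sum_{k\in Z}|c_k|^2\Big)^{1/2},\qquad 2\le q<\infty. \]
\end{proposition}

The second is the sparse domination. We call $\mathcal S\subset\mathcal D$
sparse if one can choose pairwise disjoint sets $X_J\subset J$,
$J\in\mathcal S$, with $|X_J|\ge\frac12|J|$.

\begin{proposition}\label{prop:sparse}
Let $\Omega$ be a finite partition that satisfies \eqref{K}. Let $W$ be a
matrix weight, and let $A_J$, $J\in\mathcal D$, be positive definite matrices
with $A_J^2\ge\av{W}_J$. Let $1<r\le2$, let $f$ and $h$ be bounded with compact
support, and let $\mathcal I\subset\mathcal D$ be finite. Then there is a
sparse collection $\mathcal S$ such that
\begin{align}
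 \sum_{I\in\mathcal I}\int_I|W^{1/2}\Delta_If|^2
 &\lesssim r'\sum_{J\in\mathcal S}\big(\av{A_Jf}^*_{r,J}\big)^2|J|,\label{sp1}\\
 \sum_{I\in\mathcal I}\int_I|(\Delta_If,\widetilde\Delta_Ih)|
 &\lesssim\sqrt{r'}\sum_{J\in\mathcal S}
   \av{A_Jf}^*_{r,J}\av{A_J^{-1}h}^*_{1,J}|J|.\label{sp2}
\end{align}
\end{proposition}

Inequality \eqref{sp1} is the analogue of \cite[Proposition 1]{HPV}, and
\eqref{sp2} is a polarized form of it.

\begin{proof}[Proof of Theorem \ref{thm:line} assuming Proposition \ref{prop:sparse}]
We may assume that $\Omega$ is finite. Indeed, the endpoints of a finite
subfamily of $\Omega$ cut $\R$ into a finite partition. This partition contains
the subfamily and satisfies \eqref{K} by \eqref{her}, so monotone convergence
applies. By density and duality it suffices to estimate the two expressions in
\eqref{int} for bounded $f,h$ of compact support. For this we bound the right
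hand sides of \eqref{sp1} and \eqref{sp2} independently of $\mathcal S$.
Sparseness is used in the form
\begin{equation}\label{use}
  \sum_{J\in\mathcal S}|J|\inf_J\Phi\le2\int\Phi,\qquad\Phi\ge0 .
\end{equation}

(a) Take $W=A_J=1$ and $r=\min\{2,(1+p)/2\}$. Then $r'\le2p'$ and
$(p/r)'\le2p'$. Since $\|M\|_{L^s\to L^s}\lesssim s'$, \eqref{sp2} and
\eqref{use} give
\[ |\Lambda(f,h)|\lesssim\sqrt{r'}\,\|M_rf\|_p\|M_1h\|_{p'}
   \lesssim\sqrt{p'}\cdot p'\cdot p\,\|f\|_p\|h\|_{p'} . \]

(b) Let $\sigma=w^{-1}$, $\eta=c_0/[\sigma]_{A_\infty}$ and $1/r=1-\eta$, so
that $r'\lesssim[w]_{A_2}$. Write $|f|=\varphi\sigma$ and $|h|=\gamma w$. Let
$M^\sigma$ and $M^w$ be the uncentred maximal operators of the measures
$\sigma\dd x$ and $w\dd x$. On the line their $L^s$ bounds do not depend on the
measure. H\"older's inequality with $1/r=2/3+(1/3-\eta)$ and \eqref{RH} show
that, on any interval $I$,
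\[ \av{f}_{r,I}\lesssim\av{\varphi^{3/2}\sigma}_I^{2/3}\av{\sigma}_I^{1/3}
   \le\av{\sigma}_I\inf_IM^\sigma_{3/2}\varphi,\qquad
   \av{h}_{1,I}\le\av{w}_I\inf_IM^w\gamma . \]
Moreover $\av{\sigma}_{3^kJ}\av{w}_{3^lJ}\le3^{|k-l|}[w]_{A_2}$, so the tails
can be summed. By \eqref{sp2} with $W=A_J=1$, and by \eqref{use},
\[ |\Lambda(f,h)|\lesssim[w]_{A_2}^{3/2}\int M^\sigma_{3/2}\varphi\;M^w\gamma
   \lesssim[w]_{A_2}^{3/2}\|\varphi\|_{L^2(\sigma)}\|\gamma\|_{L^2(w)} . \]
The last two norms are $\|f\|_{L^2(w)}$ and $\|h\|_{L^2(w^{-1})}$.

(c) We adapt the treatment of sparse sums in \cite{NPTV}. Let $U$ be a matrix
weight, and put $\eta=c_0/[U]_{A_\infty}$, $1/r=1-\eta$ and $1/s=1/2+\eta$. For
a constant matrix $B$ and the standard basis $(v_i)$ of $\C^d$ we have
$\|BU^{1/2}\|^2\le\sum_i(UB^*v_i,B^*v_i)$, and each summand obeys \eqref{RH}.
H\"older's inequality with $1/r=(1/2-2\eta)+1/s$ therefore gives
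\begin{equation}\label{hol}
  \av{Bg}_{1,I}\le\av{Bg}_{r,I}
  \lesssim\big\|B\av{U}_I^{1/2}\big\|\,\av{U^{-1/2}g}_{s,I}.
\end{equation}
Note also that $r'=1/\eta$ and $\|M_s\|_{L^2\to L^2}^2\lesssim1/\eta$.

Put $Q=[W]_{A_2}$. Enlarging the smaller of the two intervals shows that
\[ \big\|\av{W}_{3^lJ}^{1/2}\av{W^{-1}}_{3^kJ}^{1/2}\big\|^2\le3^{|k-l|}Q . \]
Hence the series $A_J^2=\sum_{l\ge0}9^{-l}\av{W}_{3^lJ}$ converges, and
\[ A_J^2\ge\av{W}_J,\qquad
   \big\|A_J\av{W^{-1}}_{3^kJ}^{1/2}\big\|^2\lesssim3^kQ,\qquad
   \big\|A_J^{-1}\av{W}_{3^kJ}^{1/2}\big\|^2\le9^k . \]
Let $r,s$ be the exponents attached to $U=W^{-1}$, and let $\tilde s$ be the
exponent $s$ attached to $U=W$. We apply \eqref{hol} on each $3^kJ$ and sum
over $k$ to get
\[ \av{A_Jf}^*_{r,J}\lesssim Q^{1/2}\inf_JM_s(W^{1/2}f),\qquad
   \av{A_J^{-1}h}^*_{1,J}\lesssim\inf_JM_{\tilde s}(W^{-1/2}h). \]
Now \eqref{sp1}, \eqref{sp2} and \eqref{use} yield
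\begin{align*}
 \|G_Wf\|_2^2&\lesssim Q\,[W^{-1}]_{A_\infty}^2\|W^{1/2}f\|_2^2,\\
 |\Lambda(f,h)|&\lesssim Q^{1/2}[W^{-1}]_{A_\infty}[W]_{A_\infty}^{1/2}
   \|W^{1/2}f\|_2\|W^{-1/2}h\|_2 ,
\end{align*}
which proves (c).

For optimality take the dyadic partition, which has $K=4$. For (a) and (b) see
\cite{B,Ler}. For $G_W$ it is enough to consider $d=1$. Let $\varepsilon>0$ be
small, and set
\[ w=|x|^{1-\varepsilon},\qquad
   f=x^{\varepsilon-1}1_{[2^{-1/\varepsilon},1]} . \]
Then $[w]_{A_2}\simeq\|f\|_{L^2(w)}^2\simeq1/\varepsilon$, and
$|\widehat f|\simeq1/\varepsilon$ on $[0,\frac18]$. Let
$\omega=(2^{-k-1},2^{-k})$ with $k\ge3$, and let $j\le-k-5$. The function
$u=\psi_{\omega,j}(D)f$ has $\|u\|_2^2\simeq2^j\varepsilon^{-2}$ and
$\|u\|_\infty\lesssim2^j\varepsilon^{-1}$. So at least half of $\|u\|_2^2$
comes from $|x|\ge c2^{-j}$, and
$\int|u|^2w\gtrsim2^{j\varepsilon}\varepsilon^{-2}$. Summing over $j$ and $k$
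gives
$\|G_wf\|_2^2\gtrsim\varepsilon^{-4}\simeq[w]_{A_2}^3\|f\|_{L^2(w)}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Assume (i). To $R_j=\{a,\dots,b\}$ attach the interval
$\omega_j=(a-\frac12,b+\frac12)$. These intervals partition $\R$ and satisfy
\eqref{K}. Let $f$ be a trigonometric polynomial, and let $\phi\ne0$ be a
Schwartz function with spectrum in $(-\frac12,\frac12)$. For $T\ge1$,
\[ P_{\omega_j}\big(f\,\phi(\cdot/T)\big)=f_j\,\phi(\cdot/T). \]
Apply Theorem \ref{thm:line}(a) to $f\phi(\cdot/T)$, divide by $T^{1/p}$ and
let $T\to\infty$. This gives the upper estimate in \eqref{LP}. The lower
estimate follows from the upper one for $p'$, because
$\int f\bar g=\sum_j\int f_j\overline{g_j}$. Thus (ii) holds, and (ii) implies
(iii).

Suppose now that (i) fails. Given $n$, some range $[t,2t)$ contains $n^2$ of
the lengths. Hence $n$ of them lie in a range $[T,T+T/n]$ with $T$ an integer.
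This remains true after finitely many lengths are removed, so we can choose
such groups for $n=1,2,\dots$ using disjoint sets of indices. Form a partition
of $\Z$ in which each group appears as a block of consecutive intervals, by
placing the blocks and the unused intervals alternately on the left and on the
right.

If the $n$th block starts at $a$, its $i$th interval contains $a+iT-1$. For
$f=\sum_{i=1}^ne((a+iT-1)x)$ the square function is therefore identically
$n^{1/2}$, whereas $\|f\|_p$ is of order $n^{1-1/p}$. So this partition
violates \eqref{LP} for every $p\ne2$, and (iii) fails.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sidon}]
We use two classical results about a set $\Gamma$ of nontrivial characters of a
compact abelian group. Say that $\Gamma$ is $\alpha$-separating, where
$\alpha>0$, if for every finite nonempty $A\subset\Gamma$ there are at least
$2^{\alpha|A|}$ points of the group such that any two of them satisfy
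\[ \max_{\gamma\in A}|\gamma(x)-\gamma(y)|\ge\alpha . \]
Pisier's theorem \cite{P1,P2} states that an $\alpha$-separating set is a Sidon
set. Rudin's inequality \cite[Section 5.7]{Ru} states that a Sidon set
satisfies
\[ \Big\|\sum_{\gamma\in\Gamma}c_\gamma\gamma\Big\|_q
   \le C_\Gamma\sqrt q\,\|c\|_{\ell^2},\qquad 2\le q<\infty. \]
For finite $\Gamma\subset\Z\setminus\{0\}$ the constant can be taken to depend
only on $\alpha$. To see this, place the countably many finite
$\alpha$-separating subsets of $\Z\setminus\{0\}$ on different coordinates of
$\T^{\mathbb N}$. Their union is $\alpha$-separating, since one can take
products of the separated point sets, and the two theorems apply to it.

Condition \eqref{K} is invariant under dilations, so let $j=0$. It suffices to
treat the even and the odd elements of $Z$ separately. Let $\Gamma$ be one of
these two sets, translated so that it avoids $0$. We claim that $\Gamma$ is
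$\alpha$-separating with $\alpha=1/(36K)$.

Let $A=\{a_1<\dots<a_n\}\subset\Gamma$. If $n=1$, use the points $0$ and
$1/(2a_1)$. If $n\ge2$, consider the differences $v_i=a_{i+1}-a_i\ge2$. The
$a_i$ come from points $\xi_1<\dots<\xi_n$ of $E$ with
$|\xi_{i+1}-\xi_i-v_i|<1$, and so
$\frac12v_i\le\xi_{i+1}-\xi_i\le\frac32v_i$. By \eqref{her},
\[ \sum_{i:\ v_i\le t}v_i\le3Kt . \]
Thus each range $[2^k,2^{k+1})$ contains $v_i$ for at most $6K$ indices $i$.
Choose one difference from each occupied range, and keep only the most popular
residue class of $k$ modulo $3$. We obtain differences $u_1<\dots<u_m$ with
\[ u_{l+1}\ge4u_l,\qquad m\ge\frac{n-1}{18K}\ge\alpha n . \]

For $\epsilon\in\{0,1\}^m$ put $x_\epsilon=\sum_l\epsilon_l/(2u_l)$. Let
$\epsilon\ne\epsilon'$, let $l$ be the first index at which they differ, and
put $\tau=x_\epsilon-x_{\epsilon'}$. Then $u_l\tau$ is within
$\frac12\sum_{k\ge1}4^{-k}=\frac16$ of $\pm\frac12$. Writing
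$u_l=a_{i+1}-a_i$, we find
\[ \sqrt3\le|e(u_l\tau)-1|=|e(a_{i+1}\tau)-e(a_i\tau)|
   \le|e(a_{i+1}\tau)-1|+|e(a_i\tau)-1| . \]
Hence $|e(ax_\epsilon)-e(ax_{\epsilon'})|\ge\sqrt3/2\ge\alpha$ for $a=a_i$ or
for $a=a_{i+1}$. The $2^m$ points $x_\epsilon$ prove the claim.
\end{proof}

We turn to Proposition \ref{prop:sparse}, keeping $\Omega$ finite. The
functions $f$ and $h$ are handled by the same argument, so we consider two
cases together.
\begin{itemize}
\item[(A)] Functions are $\C^d$-valued, $T_I=\Delta_I$, $1<r\le2$, $q=r'$ and
$\beta=\sqrt{r'}$.
\item[(B)] Functions are $\ell^2(\Omega;\C^d)$-valued,
$T_I=\widetilde\Delta_I$, $r=1$, $q=\infty$ and $\beta=1$.
\end{itemize}
We say that $F\in L^2$ is \emph{$j$-localized} if $\widehat F$ is supported in
$\{\delta\le2^{j+3}\}$ and if, in case (B), each $\widehat{F_\omega}$ is also
supported in $\overline\omega$. For an interval $L$ with centre $c_L$ let
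$\rho_L(x)=(1+|x-c_L|/|L|)^{-1}$.

\begin{lemma}\label{lem:local}
If $F$ is $j$-localized and $|L|=2^{-j}$, then
\[ \av{F}_{q,L}\lesssim\beta\Big(\frac1{|L|}\int|F|^2\rho_L^8\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
By translation and dilation, let $j=0$ and $L=[0,1)$. Fix a Schwartz function
$\phi$ with spectrum in $[-1,1]$ and $|\phi|\ge1$ on $L$. Put $v=\phi F$. It is
enough to show that $\av{v}_{q,L}\lesssim\beta\|v\|_2$.

In case (B), each $\widehat{v_\omega}$ is supported in a set of measure at most
$20$. So $|v_\omega(x)|^2\le20\|v_\omega\|_2^2$, and we sum over $\omega$.

In case (A), $\widehat v$ is supported in $E+[-9,9]$. With
$Z'=Z+\{-9,\dots,9\}$ we therefore have
\[ v(x)=\int_0^1e(tx)\sum_{k\in Z'}\widehat v(k+t)\,e(kx)\dd t . \]
The set $Z'$ is a union of $19$ translates of $Z$, so Proposition
\ref{prop:sidon} holds for it as well. We apply it to each coordinate and use
Minkowski's inequality:
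\[ \av{v}_{q,L}\lesssim\sqrt q\int_0^1
   \Big(\sum_k|\widehat v(k+t)|^2\Big)^{1/2}\dd t\le\sqrt q\,\|v\|_2 .\qedhere \]
\end{proof}

The next lemma is the estimate between two generations of stopping intervals.
It is a dual form of the multi-frequency Calder\'on--Zygmund argument of
\cite{TW,NOT,BCD}, organized as in the tree estimate of Lacey--Thiele
\cite{LT}.

\begin{lemma}\label{lem:corona}
Let $g$ be bounded with compact support. Let $\mathcal F$ be a finite
collection of dyadic subintervals of $J\in\mathcal D$, and suppose that
$\inf_IM_r(g1_{3J})\le\lambda$ for every $I\in\mathcal F$. Then
\[ \sum_{I\in\mathcal F}|I|\sup_I|T_Ig|^2
   \lesssim\beta^2\big(\lambda+\av{g}^*_{r,J}\big)^2|J| . \]
\end{lemma}

\begin{proof}
Assume $\mathcal F\ne\emptyset$. Choose any points $x_I\in I$ and any vectors
$a_I=(a_{I,\omega})\in\ell^2(\Omega;\C^d)$ with $\sum_I|a_I|^2=1$. For
$|I|=2^{-j}$ define $F_{I,\omega}$ by
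\[ \widehat{F_{I,\omega}}(\xi)=|I|^{1/2}a_{I,\omega}\,
   \psi_{\omega,j}(\xi)\,e(-x_I\xi), \]
with $\widetilde\psi$ in place of $\psi$ in case (B). Let
$F_I=\sum_\omega F_{I,\omega}$ in case (A), and let $F_I=(F_{I,\omega})_\omega$
in case (B). Put $F_j=\sum_{|I|=2^{-j}}F_I$ and $F=\sum_jF_j$. Then
$\sum_I|I|^{1/2}(T_Ig(x_I),a_I)=\int(g,F)$, so it suffices to prove
\begin{equation}\label{goal}
  \int|g||F|\lesssim\beta\big(\lambda+\av{g}^*_{r,J}\big)|J|^{1/2}.
\end{equation}

\emph{Orthogonality.} The $\omega$ are disjoint. Plancherel's theorem and the
bounds for the symbols and their fourth derivatives thus give
\begin{equation}\label{decay}
  \int|F_I|^2\rho_I^{-8}\lesssim|a_I|^2 .
\end{equation}
Since $\sum_{|I|=2^{-j}}\rho_I^8\lesssim1$, the Cauchy--Schwarz inequality
yields $\|F_j\|_2^2\lesssim\sum_{|I|=2^{-j}}|a_I|^2$. By \eqref{supp}, the
spectra of the $F_j$ have bounded overlap. Therefore
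\[ u=\Big(\sum_I|a_I|^2\frac{1_I}{|I|}\Big)^{1/2},\qquad
   V=\Big(|F|^2+\sum_j|F_j|^2+u^2\Big)^{1/2} \]
satisfy $\|u\|_2=1$ and $\|V\|_2\lesssim1$.

Let now $L\in\mathcal D$, $|L|=2^{-j}$, be such that $3L$ contains no member of
$\mathcal F$. We estimate $F=F_{\ge j}+F_{<j}$ on $L$, where
$F_{<j}=\sum_{i<j}F_i$.

\emph{Short intervals.} Every $I\in\mathcal F$ with $|I|\le|L|$ is disjoint
from $3L$. Cut $L$ into intervals $I'$ of length $|I|$. On each of them we
apply Lemma \ref{lem:local} to $F_I$, and then use \eqref{decay} and
$\rho_I\rho_{I'}\le|I|/\dist(I,L)$. This gives
\[ \av{F_I}_{q,L}\lesssim\beta\,\frac{|a_I|}{|I|^{1/2}}
   \Big(\frac{|I|}{\dist(I,L)}\Big)^4
   \lesssim\beta\,|I|^3\int_I\frac{u(y)\dd y}{\dist(y,L)^4}. \]
Summing first over the $I$ of a given length, and then over the lengths, we get
\begin{equation}\label{short}
  \av{F_{\ge j}}_{q,L}\lesssim\beta\,|L|^3\int_{\R\setminus3L}
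  \frac{u(y)\dd y}{\dist(y,L)^4}\lesssim\beta\inf_LM_2V .
\end{equation}

\emph{Long intervals.} The function $F_{<j}$ is $j$-localized. Let
$\mu=\min\{1,(2-2^{-j-2}\delta)_+\}$. By \eqref{supp}, $\mu(D)F_i$ equals $F_i$
for $i<j$ and vanishes for $i\ge j+4$. So
\[ F_{<j}=\mu(D)Y,\qquad\text{where}\quad Y=F-\sum_{i=j}^{j+3}F_i,\quad
   |Y|\le3V . \]
We have $|\mu|\le1$ and $|\mu'|\le|L|$. By Plancherel's theorem and the product
rule, $\mu(D)$ is bounded on $L^2(\rho_L^{-2})$ with an absolute constant. By
duality the same holds on $L^2(\rho_L^2)$. Lemma \ref{lem:local} then gives
\begin{equation}\label{long}
  \av{F_{<j}}_{q,L}\lesssim\beta\Big(\frac1{|L|}\int V^2\rho_L^2\Big)^{1/2}
  \lesssim\beta\inf_LM_2V .
\end{equation}

\emph{Summation.} Let $\mathcal L$ consist of the maximal dyadic $L\subset3J$
for which $3L$ contains no member of $\mathcal F$. As $\mathcal F$ is finite
and nonempty, $\mathcal L$ partitions $3J$ into intervals shorter than $J$. If
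$\widehat L$ is the parent of $L\in\mathcal L$, then $3\widehat L$ contains
some $I\in\mathcal F$. Hence
$\av{g}_{r,L}\le6\inf_IM_r(g1_{3J})\le6\lambda$. By H\"older's inequality,
\eqref{short} and \eqref{long},
\[ \int_{3J}|g||F|\le\sum_{L\in\mathcal L}|L|\av{g}_{r,L}\av{F}_{q,L}
   \lesssim\beta\lambda\int_{3J}M_2V\lesssim\beta\lambda|J|^{1/2}. \]
The last step holds because $M_2$ maps $L^2$ to $L^{2,\infty}$.

The rest of the line is tiled by the translates $L_n=J+n|J|$ with $|n|\ge2$.
For these all members of $\mathcal F$ are short. As $u$ is supported in $J$,
the first inequality in \eqref{short} gives
$\av{F}_{q,L_n}\lesssim\beta|n|^{-4}|J|^{-1/2}$. Therefore
\[ \int_{\R\setminus3J}|g||F|
   \lesssim\beta|J|^{1/2}\sum_{|n|\ge2}|n|^{-4}\av{g}_{r,L_n}
   \lesssim\beta|J|^{1/2}\sum_{k\ge2}3^{-3k}\av{g}_{r,3^kJ}
   \le\beta|J|^{1/2}\av{g}^*_{r,J}. \]
This proves \eqref{goal}.
\end{proof}

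\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Given $J\in\mathcal I$, its stopping children are the maximal
$L\in\mathcal I$, $L\subset J$, that satisfy at least one of
\begin{align}
 \tr\big(A_J^{-1}\av{W}_LA_J^{-1}\big)&>6d,\label{st1}\\
 \inf_LM_r(1_{3J}A_Jf)&>36\,\av{A_Jf}_{r,3J},\label{st2}\\
 \inf_LM_1(1_{3J}A_J^{-1}h)&>36\,\av{A_J^{-1}h}_{1,3J}.\label{st3}
\end{align}
The children are disjoint. For those that satisfy \eqref{st1} we use the trace
argument of \cite{HPV}:
\[ 6d\sum_L|L|\le\int_J\tr\big(A_J^{-1}WA_J^{-1}\big)\le d\,|J|, \]
since $\av{W}_J\le A_J^2$. The operator $M$ is of weak type $(1,1)$ with
constant $2$, so each of \eqref{st2} and \eqref{st3} also accounts for measure
at most $|J|/6$. Altogether the children cover at most half of $J$.

Let $\mathcal S$ consist of the maximal members of $\mathcal I$, their
children, the children of these, and so on. It is sparse, with $X_J$ the part
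of $J$ not covered by its children. For $J\in\mathcal S$, let $\mathcal F(J)$
be the set of $I\in\mathcal I$ that lie in $J$ but in none of its children.
These sets partition $\mathcal I$, and every $I\in\mathcal F(J)$ violates all
of \eqref{st1}--\eqref{st3}. Since $\av{g}_{r,3J}\le9\av{g}^*_{r,J}$, the two
cases of Lemma \ref{lem:corona} give
\begin{align}
 \sum_{I\in\mathcal F(J)}|I|\sup_I|\Delta_I(A_Jf)|^2
  &\lesssim r'\big(\av{A_Jf}^*_{r,J}\big)^2|J|,\label{c1}\\
 \sum_{I\in\mathcal F(J)}|I|\sup_I|\widetilde\Delta_I(A_J^{-1}h)|^2
  &\lesssim\big(\av{A_J^{-1}h}^*_{1,J}\big)^2|J|.\label{c2}
\end{align}

The constant matrix $A_J$ commutes with $\Delta_I$ and $\widetilde\Delta_I$.
For $I\in\mathcal F(J)$, the failure of \eqref{st1} thus lets us replace the
weight by $A_J^2$:
\[ \int_I|W^{1/2}\Delta_If|^2
   \le\sup_I|\Delta_I(A_Jf)|^2\int_I\tr\big(A_J^{-1}WA_J^{-1}\big)
   \le6d\,|I|\sup_I|\Delta_I(A_Jf)|^2 . \]
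Summing over $I$ by \eqref{c1}, and then over $J\in\mathcal S$, we obtain
\eqref{sp1}. Finally,
\[ (\Delta_If,\widetilde\Delta_Ih)
   =\big(\Delta_I(A_Jf),\widetilde\Delta_I(A_J^{-1}h)\big), \]
so the Cauchy--Schwarz inequality on each $\mathcal F(J)$, together with
\eqref{c1} and \eqref{c2}, gives \eqref{sp2}.
\end{proof}

\end{document}
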